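\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Opt}{\mathsf{Opt}}
\newcommand{\out}{\mathrm{outliers}}
\newcommand{\profit}{\mathsf{profit}}
\newcommand{\rem}{\mathsf{rem}}
\newcommand{\e}{\epsilon}
\newcommand{\E}{\mathrm{E}}
\newcommand{\para}[1]{\medskip\noindent\textbf{#1}}

\title{Approximation Schemes for Flow Time with Outliers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Jobs with profits are released over time and may be processed
preemptively on $m$ identical machines. We must select jobs whose profits reach
a hard target, and schedule them with minimum total flow time. Gupta,
Krishnaswamy, Kumar and Segev (2009) gave an $O(\log P)$-approximation for unit
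profits, where $P$ is the ratio of the longest processing time to the shortest.
We prove the following for $n$ jobs with \emph{arbitrary} profits.
\begin{itemize}
\item For \emph{every fixed $m$}, there is an exact pseudo-polynomial algorithm
and a fully polynomial-time approximation scheme.
\item When \emph{$m$ is part of the input}, there is a randomized
quasi-polynomial-time approximation scheme. It runs in polynomial time once $m$
exceeds a polylogarithmic function of $n$.
\item For \emph{all $m$}, there is a polynomial-time
$O(1+\log\min\{P,n/m\})$-approximation that does not migrate jobs.
\end{itemize}
To our knowledge the first two results are new even without outliers, for the
classical problem $P|r_j,pmtn|\sum F_j$.
\end{abstract}

\section{Introduction}

A scheduler that may turn some jobs away can give much better service to the
rest. \emph{If it must still earn a prescribed profit, how closely can it
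approximate the best possible flow time?} The known guarantee is logarithmic,
even for one machine and equal profits. In this paper we give approximation
schemes.

Formally, there are $m$ identical machines and $n\ge m$ jobs. Job $j$ has an
integer release date $r_j$, an integer processing time $p_j\ge1$, and a profit
$\pi_j\ge0$. Given a target $0<\Pi\le\sum_j\pi_j$, we select a set $S$ with
$\sum_{j\in S}\pi_j\ge\Pi$ and schedule it. A job may be preempted and resumed
on any machine, but may not use two machines at once. If $j$ completes at time
$C_j$, its \emph{flow time} is $F_j=C_j-r_j$, and we minimize
$\sum_{j\in S}F_j$. This is the problem $P|r_j,pmtn,\out|\sum F_j$. We write
$P=\max_jp_j/\min_jp_j$.

Gupta, Krishnaswamy, Kumar and Segev~\cite{GKKS09} gave an
$O(\log P)$-approximation for unit profits. They also showed that their linear
program has an integrality gap of $\Omega(\log P)$ on a single machine. We know
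of no later improvement. Unit profits with $\Pi=n$ give the classical problem
$P|r_j,pmtn|\sum F_j$. Even for that problem, and even on two machines, the best
polynomial-time guarantee known to us is the $O(\log\min\{P,n/m\})$ of Leonardi
and Raz~\cite{LR07}.

\subsection{Our results}

All our algorithms allow arbitrary profits and always meet the profit target.
Throughout, $0<\e\le1/2$, and running times omit a factor polynomial in the
input length.

\para{A constant number of machines.} Our first result is proved in
Section~\ref{sec:few}.

\begin{theorem}\label{thm:few}
The problem $P|r_j,pmtn,\out|\sum F_j$ can be solved exactly in time
$(\sum_jp_j)^{O(m)}$, and within a factor $1+\e$ in time $(n/\e)^{O(m)}$. In
particular, it has an FPTAS for every fixed $m$.
\end{theorem}

An exact polynomial-time algorithm would imply $\mathrm{P}=\mathrm{NP}$. On one
machine the problem contains knapsack (release the jobs far apart), and on two
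it is NP-hard without outliers~\cite{DLY90}. The proof of
Theorem~\ref{thm:few} finds times at which the queue of small jobs in an optimal
schedule can be described by $O(m)$ numbers. There are enough such times to
support a dynamic program.

\para{Any number of machines.} In Section~\ref{sec:many} we show that a
configuration LP can be rounded with almost no loss when $m$ is at least
polylogarithmic. Together with Theorem~\ref{thm:few}, this covers every $m$.

\begin{theorem}\label{thm:all}
There is a randomized algorithm for $P|r_j,pmtn,\out|\sum F_j$ that returns a
$(1+\e)$-approximation with probability at least $1/2$ in time
$(n/\e)^{O(m_0)}$, where $m_0=\Theta(\e^{-4}\log^6(n/\e))$. If $m\ge m_0$, it
runs in time $(n/\e)^{O(1/\e)}$.
\end{theorem}

So the problem is not APX-hard unless NP has randomized quasi-polynomial-time
algorithms. It is strongly NP-hard when $m$ is part of the input~\cite{BCDP15},
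so it has no FPTAS unless $\mathrm{P}=\mathrm{NP}$.

\para{Polynomial time without migration.} The schedules above may move a job
between machines, while those of~\cite{GKKS09} do not. In
Section~\ref{sec:log} we use the case $m=1$ of our dynamic program to strengthen
the theorem of~\cite{GKKS09} while keeping this feature.

\begin{theorem}\label{thm:log}
For $P|r_j,pmtn,\out|\sum F_j$ there is a deterministic polynomial-time
$O(1+\log\min\{P,n/m\})$-approximation algorithm whose schedule is
non-migratory.
\end{theorem}

We do not obtain a polynomial-time scheme for all $m$. When $m$ is unbounded but
well below $m_0$, our scheme takes quasi-polynomial time, and
Theorem~\ref{thm:log} is the best polynomial-time guarantee that we prove.

\subsection{Related work}

\noindent\textbf{Flow time without outliers.}
The approximability of preemptive flow time appears among the open problems of
Schuurman and Woeginger~\cite{SW99}. The closest earlier result to
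Theorems~\ref{thm:few} and~\ref{thm:all} is Bansal's approximation
scheme~\cite{Bansal05}. Its running time is $n^{O(m\log n/\e^2)}$, which is
quasi-polynomial for fixed $m$. The lower bounds of~\cite{GK07,GKM08}, which
reach $\Omega(\log^{1-\e}P)$, belong to the model in which migration is
forbidden, so they do not conflict with Theorem~\ref{thm:all}. Weighted flow
time on a single machine has a PTAS~\cite{ARW23}.

\para{Scheduling with outliers.}
The model goes back to work of Charikar and Khuller~\cite{CK06} on broadcast
scheduling. Gupta et al.~\cite{GKKS09} also treat weighted completion time and
generalized assignment. Saha and Srinivasan~\cite{SS10} improved their bound for
the latter.

\para{Techniques.}
Our exchange argument is related to the irreducible schedules of Baptiste et
al.~\cite{BBCDKS07} for jobs of equal length. Dynamic programs indexed by a time
interval and a prefix of a sorted job list are familiar from Baptiste's work,
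e.g.~\cite{Baptiste06}. Searching over intervals whose job sets have
descriptions of bounded size is also the strategy of a recent preprint on
three-machine scheduling with precedence constraints~\cite{OpenAI26}. In
Section~\ref{sec:many} we adapt linear grouping~\cite{FL81} and use dependent
rounding in the style of~\cite{SS10,Bansal19}, analyzed with a concave estimator
as in~\cite{HO14}. The scheduling rule of Section~\ref{sec:log} and its volume
argument are adapted from~\cite{LR07,AALR02,CKZ01}.

\section{Notation and Preliminaries}\label{sec:prelim}

Let $[k]=\{1,\dots,k\}$. The \emph{volume} of a set of jobs is its total
processing time. For an integer $t$, \emph{slot $t$} is the interval $[t,t+1)$.
A schedule is \emph{integral} if the set of running jobs is constant within each
slot. Amounts of work in $[0,1]$, one for each job and with sum at most $m$, can
always be processed within one slot: fill the machines one after another,
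wrapping a job around to the next machine when necessary~\cite{McN59}.

For use in Section~\ref{sec:log}, we allow the slightly more general \emph{cost}
$\sum_{j\in S}(F_j+\gamma p_j)$, where $\gamma\in\{0,\dots,n\}$. Unless stated
otherwise $\gamma=0$. The optimal cost is $\Opt$, and it is at least the volume
of any optimal set.

An instance has \emph{horizon $T$} if all $r_j\ge1$ and the integer $T$ is at
least $\gamma$ and at least $\max_jr_j+\sum_jp_j$. Then $n\le T$, and every
optimal schedule ends by time $T$. The following routine reductions are proved
in Appendix~\ref{app:prelim}.

\begin{lemma}\label{lem:prelim}
\leavevmode
\begin{enumerate}
\item[(i)] Some optimal schedule is integral.
\item[(ii)] Every instance reduces in polynomial time to an equivalent one with
horizon $O(n\sum_jp_j)$.
\item[(iii)] In time polynomial in the input length and $1/\e$, we can construct
at most $n$ instances with horizon $O(n^4/\e)$ whose feasible solutions convert
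to feasible solutions of the original. For one of them, every
$\alpha$-approximation converts to an $\alpha(1+\e)$-approximation.
\end{enumerate}
\end{lemma}

\section{A Constant Number of Machines}\label{sec:few}

In this section we solve an instance with horizon $T$, for any $\gamma$, in time
$T^{O(m)}$.

The obstacle to dynamic programming is that the set of waiting jobs can be
complicated. On several machines, an optimal schedule may run a long job while
many short ones wait. However, we will see that when a long job overtakes a
short one in this way, it runs again in the next slot in which the short one
runs. We therefore follow the longest waiting job below some threshold until it
runs, then the longest job waiting below that one, and so on. Each step ties up
one more machine, so we stop within $m$ steps. At that time the waiting jobs
below the threshold are all unstarted, and they are described by $m$ thresholds
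on release date and size.

\subsection{A Canonical Optimal Schedule}

Fix an optimal set $S$, and call its jobs \emph{selected}. In an integral
schedule, a selected job $j$ is \emph{alive} in slot $t$ if $r_j\le t<C_j$. An
alive job either \emph{runs} or \emph{waits}. Let $q_j(t)$ be its remaining
processing time at time $t$, and let $\alpha_j(t)$ be the first time
$\tau\ge r_j$ with $q_j(\tau)=q_j(t)$. The \emph{height} of $j$ in slot $t$ is
\[ h_j(t)=\big(q_j(t),\ \alpha_j(t),\ j\big). \]
Heights are compared lexicographically. Distinct jobs have distinct heights. A
job keeps its height when it waits, and its height drops when it runs.

The \emph{initial height} of any job, selected or not, is $h_j=(p_j,r_j,j)$. We
number the jobs so that $h_1<\dots<h_n$.

\begin{lemma}[Overtaking]\label{lem:overtake}
There is an optimal integral schedule of $S$ with the following property.
Suppose that $a$ waits and $b$ runs in slot $s$, and $h_b(s)>h_a(s)$. Let $t$ be
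the next slot in which $a$ runs. Then $b$ runs in slot $t$, and $h_b(t)>h_a(t)$.
\end{lemma}

\begin{proof}
Let $\sigma_\tau$ be the sum of $q_j(\tau)$ over the jobs running in slot
$\tau$. Choose an optimal integral schedule for which
$(\sigma_0,\sigma_1,\dots)$ is lexicographically smallest.

We first resolve ties, for $\tau=0,1,\dots$ in turn. If a waiting job is lower
than a running job in slot $\tau$ and has the same remaining processing time,
exchange the schedules of the two jobs from slot $\tau$ onwards. This preserves
the cost, the sequence $\sigma$, and all heights up to time $\tau$. It replaces
a running job by a lower one, so finitely many exchanges suffice. Afterwards,
\begin{equation}\label{eq:ties}
\text{if $a$ waits and $b$ runs in slot $\tau$ and $h_b(\tau)>h_a(\tau)$, then
$q_b(\tau)>q_a(\tau)$.}
\end{equation}

Now take $a,b,s,t$ as in the statement. We claim that $b$ stays alive and higher
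than $a$ up to slot $t$. Suppose this holds in a slot $\tau\in[s,t)$. If $b$
waits there, nothing changes. If it runs, \eqref{eq:ties} gives
$q_b(\tau+1)\ge q_a(\tau+1)\ge1$, and
$\alpha_b(\tau+1)=\tau+1>\alpha_a(\tau+1)$. The claim follows.

If $b$ waited in slot $t$, we could give slot $s$ to $a$ instead of $b$, and
slot $t$ to $b$ instead of $a$. Neither completion time would increase, because
$b$ runs again after slot $t$. The values $\sigma_\tau$ for $\tau<s$ would be
unchanged, and $\sigma_s$ would decrease by~\eqref{eq:ties}. This contradicts
the choice of the schedule.
\end{proof}

We fix this schedule for the rest of the section and call it \emph{canonical}.
It is used only in the analysis.

\subsection{Descents and Cuts}

A \emph{descent} with parameter $k\in[n]$ starts at a slot
$t_0\in\{0,\dots,T\}$ with threshold $\eta_0=h_k$. For $i=1,2,\dots$ it does the
following.
\begin{itemize}
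\item If no job waits in slot $t_{i-1}$ at height at most $\eta_{i-1}$, it
stops, and we set $\ell=i-1$.
\item Otherwise let $a_i$ be the highest such job, let $\eta_i$ be its height,
and let $t_i$ be the next slot in which it runs.
\end{itemize}
Thus $t_0<t_1<\cdots$ and $\eta_0\ge\eta_1>\eta_2>\cdots$. The descent
\emph{ends} at slot $t_\ell$, and its \emph{job set} is
\[ U=\{j\in[n]: r_j>t_\ell\}\ \cup\ \bigcup_{i=1}^{\ell}
   \{j\in[n]: r_j>t_{i-1},\ h_j>\eta_i\}. \]
Call a set of jobs a \emph{staircase} if it is a union of at most $m+1$ sets of
the form $\{j: r_j>\tau,\ j>i\}$, with integers $0\le\tau\le T$ and
$0\le i\le n$. There are $T^{O(m)}$ staircases.

\begin{lemma}[Descent]\label{lem:descent}
Every descent with parameter $k$ has the following properties.
\begin{enumerate}
\item[(i)] If $1\le i\le\ell$ and a job runs at height at least $\eta_i$ in a
slot $\tau\in[t_{i-1},t_\ell]$, then it runs in every slot $t_{i'}\ge\tau$. In
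particular it runs in slot $t_\ell$.
\item[(ii)] We have $\ell\le m$, so $U$ is a staircase.
\item[(iii)] A job that waits in slot $t_\ell$ at height at most $h_k$ has not
started, and belongs to $U$.
\item[(iv)] Let $j\le k$ be a selected job that does not run in slot $t_\ell$.
If $j\in U$, it has not started by time $t_\ell$. If $j\notin U$, it has
completed by that time.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We may assume $\tau<t_\ell$. Choose $g\ge i$ with $t_{g-1}\le\tau<t_g$. The
job $a_g$ waits in slot $\tau$ at height $\eta_g\le\eta_i$, so our job is higher
than $a_g$. By Lemma~\ref{lem:overtake}, our job runs in slot $t_g$ at a height
above $\eta_g$. Repeat the argument from slot $t_g$.

(ii) By (i), $a_i$ runs in each of the slots $t_i,\dots,t_\ell$. For $g>i$ the
job $a_g$ waits in slot $t_{g-1}$, so $a_g\ne a_i$. Hence $\ell$ distinct jobs
run in slot $t_\ell$. Also, $h_j$ increases with $j$, so each condition
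$h_j>\eta_i$ is a lower bound on $j$.

(iii) Let $j$ be such a job and let $\eta$ be its height. The descent has
stopped, so $\eta>\eta_\ell$. Hence $\eta_i<\eta\le\eta_{i-1}$ for some $i\ge1$.
The height of $j$ was never below $\eta$, so by (i) it does not run in any slot
of $[t_{i-1},t_\ell]$. If $r_j\le t_{i-1}$, then $j$ waits in slot $t_{i-1}$ at
height $\eta$, contrary to the choice of $a_i$. Therefore $r_j>t_{i-1}$, the job
has not started, and $h_j=\eta>\eta_i$. So $j\in U$.

(iv) Suppose $j\in U$ has started. Then $r_j>t_{i-1}$ and $h_j>\eta_i$ for some
$i$. Applying (i) to the first slot in which $j$ runs shows that it runs in slot
$t_\ell$, a contradiction. If $j\notin U$, then $r_j\le t_\ell$. Since
$h_j\le h_k$, part (iii) shows that $j$ does not wait in slot $t_\ell$. It does
not run there either, so it has completed.
\end{proof}

For $k\in[n]$, a slot is a \emph{$k$-cut} if some descent with parameter at
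least $k$ ends there. Every slot in $\{0,\dots,T\}$ is a $0$-cut. So every
$k$-cut is a $(k-1)$-cut. For each $1$-cut $t$, fix a descent that ends at $t$
and has the largest possible parameter, and let $U_t$ be its job set. For all
other slots put $U_t=\emptyset$. No job is alive in slot $0$ or slot $T$. Hence
both are $n$-cuts, with $U_0=[n]$ and $U_T=\emptyset$.

The next lemma says that few large jobs run between neighboring cuts.

\begin{lemma}\label{lem:guests}
If $k\ge1$ and $s<t$ are consecutive $k$-cuts, then at most $2m$ jobs $j>k$ run
during $[s,t)$.
\end{lemma}

\begin{proof}
Start a descent with parameter $k$ at slot $s+1$. It ends at a $k$-cut $t^*>s$,
so $t^*\ge t$. Every job that runs at a height above $h_k$ in a slot of
$[s+1,t^*]$ runs in slot $t^*$. This is trivial if $\ell=0$, and is
Lemma~\ref{lem:descent}(i) otherwise.

Suppose a job $j>k$ runs during $[s,t)$, but neither in slot $s$ nor in slot
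$t^*$. Let $\tau$ be the first slot after $s$ in which it runs. Then
$h_j(\tau)\le h_k<h_j$. So $j$ started before slot $\tau$, and therefore before
slot $s$. It thus waits in slot $s$ at height $h_j(\tau)\le h_k$ after having
started. This contradicts Lemma~\ref{lem:descent}(iii) for the descent fixed at
$s$. Hence every job to be counted runs in slot $s$ or slot $t^*$.
\end{proof}

The staircases also contain unselected jobs. To discard each of these exactly
once, we need the staircases to be nested.

\begin{lemma}\label{lem:nested}
If $s<t$ are $k$-cuts, then $U_t\cap[k]\subseteq U_s$.
\end{lemma}

\begin{proof}
Suppose $j\le k$ lies in $U_t\setminus U_s$. Then $r_j\le s<t$, so in the
descent fixed at $t$ we have $r_j>t_{i-1}$ and $h_j>\eta_i$ for some $i$. For a
slot $\tau\in[r_j,s]$, choose $i'\ge i$ with $t_{i'-1}\le\tau<t_{i'}$ and put
$f(\tau)=\eta_{i'}$. The function $f$ is non-increasing and less than $h_j$, and
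in every such slot $\tau$ some job waits at height $f(\tau)$.

Let the descent fixed at $s$ have slots $s_0<s_1<\cdots$ and thresholds
$\eta'_0,\eta'_1,\dots$. Take the least $g$ with $s_g\ge r_j$. Then
$h_j\le\eta'_g$. For $g=0$ this holds because $j\le k$, and for $g\ge1$ it holds
because $r_j>s_{g-1}$ and $j\notin U_s$. Hence $f(s_g)\le\eta'_g$.

Since a job waits in slot $s_g$ at height $f(s_g)\le\eta'_g$, the descent does
not stop at $s_g$, and $\eta'_{g+1}\ge f(s_g)\ge f(s_{g+1})$. The same reasoning
now applies to $g+1$, and so on. The descent never stops, which is a
contradiction.
\end{proof}

\subsection{The Dynamic Program}

Split job $j$ into \emph{units} $(j,1),\dots,(j,p_j)$. A \emph{block} is a
triple $(s,t,X)$, where $0\le s<t\le T$ and $X$ is a set of units. A
\emph{realization} of the block discards some jobs all of whose units lie in
$X$, and assigns every other unit of $X$ to a slot in $[s,t)$. It must respect
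release dates, put at most $m$ units in each slot, and put the units of each job
in strictly increasing slots. Each last unit $(j,p_j)$ assigned to a slot $\tau$
contributes cost $\tau+1-r_j+\gamma p_j$ and profit $\pi_j$. The total cost is
an integer between $0$ and $2T^2$.

A set $X$ of units is \emph{simple} if there are $k\in\{0,\dots,n\}$, staircases
$U,U'$, and a set $E$ of at most $4m+1$ jobs, such that $X$ consists of
\begin{itemize}
\item all units of the jobs in $([k]\cap U)\setminus(U'\cup E)$, and
\item a possibly empty interval of consecutive units of each job in $E$.
\end{itemize}
The simple sets can be listed in time $T^{O(m)}$. We build realizations by three
rules, using only blocks whose sets are simple.
\begin{enumerate}
\item \textbf{Run.} If $X$ has at most $m$ units, belonging to distinct jobs
released by time $s$, realize $(s,s+1,X)$ by assigning them all to slot $s$.
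\item \textbf{Discard.} If $X$ is the disjoint union of $X'$ and all units of
one job, extend a realization of $(s,t,X')$ to $(s,t,X)$ by discarding that job.
\item \textbf{Concatenate.} Suppose $X$ is the disjoint union of $X_1$ and
$X_2$, and for every job its units in $X_1$ precede its units in $X_2$. Combine
realizations of $(s,u,X_1)$ and $(u,t,X_2)$ into one of $(s,t,X)$.
\end{enumerate}
Each rule produces a valid realization. Rule~2 preserves cost and profit, and
Rule~3 adds them.

Let $\profit(s,t,X,c)$ be the largest profit of a realization of cost exactly
$c$ that can be built in this way, or $-\infty$ if there is none. We fill the
table in increasing order of $t-s$ and then of $|X|$. For each entry we try
every possible last rule, including every split of $c$ in Rule~3. This takes
time $T^{O(m)}$.

The realizations of $(0,T,X)$, where $X$ is the set of all units, are schedules
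of subsets of the jobs. We return one for the least $c$ with
$\profit(0,T,X,c)\ge\Pi$.

\subsection{Analysis}

It remains to show that the rules can build the canonical schedule. For $k$-cuts
$s<t$, let $X_k(s,t)$ consist of the units that the canonical schedule runs
during $[s,t)$, together with all units of the unselected jobs in
$([k]\cap U_s)\setminus U_t$. The \emph{canonical realization} of
$(s,t,X_k(s,t))$ runs the former as in the canonical schedule and discards the
latter.

\begin{lemma}\label{lem:simple}
If $s<t$ are $k$-cuts and at most $2m+1$ jobs $j>k$ run during $[s,t)$, then
$X_k(s,t)$ is simple.
\end{lemma}

\begin{proof}
Let $E$ consist of these jobs and the jobs running in slot $s$ or slot $t$, and
take $U=U_s$ and $U'=U_t$. Then $|E|\le4m+1$, and every job contributes an
interval of units to $X_k(s,t)$.

Consider $j\notin E$. If $j>k$, it contributes nothing. If $j\le k$ is
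unselected, it contributes all its units when $j\in U_s\setminus U_t$, and none
otherwise. The same holds for selected $j\le k$, by
Lemma~\ref{lem:descent}(iv). Indeed, if $j\notin U_s$ it has completed by time
$s$, and if $j\in U_t$ it has not started by time $t$. In the remaining case it
has not started by time $s$ and has completed by time $t$.
\end{proof}

\begin{lemma}\label{lem:build}
For $0\le k\le n$ and consecutive $k$-cuts $s<t$, the canonical realization of
$(s,t,X_k(s,t))$ can be built.
\end{lemma}

\begin{proof}
We use induction on $k$. For $k=0$ we have $t=s+1$. The set is simple by
Lemma~\ref{lem:simple}, and Rule~1 applies.

For $k\ge1$, let $s=u_0<\dots<u_q=t$ be the $(k-1)$-cuts in $[s,t]$. By
Lemma~\ref{lem:guests}, at most $2m+1$ jobs $j>k-1$ run during $[s,t)$. So
$X_k(s,t)$ and all the sets $X_{k-1}(s,u_i)$ are simple. By
Lemma~\ref{lem:nested}, $X_{k-1}(s,u_{i+1})$ is the disjoint union of
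$X_{k-1}(s,u_i)$ and $X_{k-1}(u_i,u_{i+1})$. The induction hypothesis and
repeated use of Rule~3 therefore build the canonical realization of
$(s,t,X_{k-1}(s,t))$. If job $k$ is unselected and lies in $U_s\setminus U_t$,
we finish with Rule~2. Otherwise $X_k(s,t)=X_{k-1}(s,t)$.
\end{proof}

Finally, let $0=u_0<\dots<u_q=T$ be the $n$-cuts. Every set $X_n(0,u_i)$ is
simple by Lemma~\ref{lem:simple}, and $X_n(0,T)$ is the set of all units.
Concatenating from left to right as above builds the canonical schedule. We have
proved the following.

\begin{theorem}\label{thm:dp}
An instance with horizon $T$ and cost $\sum_{j\in S}(F_j+\gamma p_j)$ can be
solved optimally in time $T^{O(m)}$.
\end{theorem}

Theorem~\ref{thm:few} follows by parts (ii) and (iii) of
Lemma~\ref{lem:prelim}, and it holds for every $\gamma\le n$.

\section{Many Machines}\label{sec:many}

We now take an instance with horizon $T$ and many machines. We may assume that
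$\e\le1/32$ is a power of $1/2$ and that $T\ge1/\e$. Set
\[ L=\lfloor\log_2T\rfloor+1,\qquad \delta=\frac{\e}{L},\qquad
   \theta=\frac{440L}{\delta^2},\qquad H=\frac{9\theta L^2}{\e}. \]
Throughout the section we assume
\begin{equation}\label{eq:m}
m\ \ge\ 8HL/\e\ =\ \Theta(L^6/\e^4).
\end{equation}

\subsection{A Configuration LP Relaxation}

We guess the $1/\e$ longest jobs of an optimal set and call them \emph{forced}.
We delete all other jobs that are longer than the shortest forced job. If the
optimal set has fewer than $1/\e$ jobs, we force all of them and delete the
rest. For the correct guess, every remaining unforced job has $p_j\le\e\Opt$.

A \emph{plan} $e$ for job $j$ is a set $A_e$ of $p_j$ slots in $[r_j,T)$. We
write $r_e=r_j$ and $p_e=p_j$, and let $F_e=\max A_e+1-r_e$. The relaxation is
\[
\begin{array}{lll}
\text{minimize} & \sum_e F_e x_e\\[2pt]
\text{subject to}
 & y_j=\sum_{e\text{ a plan for }j}x_e\le1 & \forall\, j\\[2pt]
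 & y_j=1 & \forall\text{ forced } j\\[2pt]
 & \sum_{e:\,t\in A_e}x_e\le m & \forall\, t\\[2pt]
 & \sum_j\pi_jy_j\ge\Pi\\[2pt]
 & x_e\ge0 & \forall\, e.
\end{array}
\]
Its value is at most $\Opt$ by Lemma~\ref{lem:prelim}(i). To separate the dual,
try each job and each last slot, and add the $p_j-1$ cheapest earlier slots
available to the job. The ellipsoid method thus gives an optimal solution
$(x,y)$ of polynomial support in time polynomial in $T$. We ignore jobs with
$y_j=0$. The \emph{mass} of a set of plans is the sum of their $x$-values.

\subsection{The Rounding Algorithm: Outline and Notation}

If every job simply follows a random plan, some slots are overloaded. Even a
small overload is dangerous, as it can leave many jobs slightly unfinished just
before a long period of full load. We therefore let only about a $1-\delta$
fraction of the selected jobs follow plans. These \emph{main} jobs will fit
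without any overload. The others, called \emph{fillers}, use the capacity that
remains.

We must also keep long main jobs from starving short fillers. So we divide the
plans into groups, and require each group to stay within its own LP load. Random
sampling does not achieve this in slots where that load is small. Stage~I
removes the difficulty by spreading the work in such slots over many plans.
Stage~II selects the jobs and their plans, and Stage~III schedules the fillers.

\para{Classes and groups.}
A job and its plans have \emph{class} $k$ if $2^k\le p_j<2^{k+1}$. A plan $e$
has \emph{level} $\ell$ if $2^\ell\le F_e<2^{\ell+1}$. There are at most $L$
classes and $L$ levels. The \emph{deadline} $d_e$ is the completion time
$r_e+F_e$ rounded up to a multiple of $\max\{1,\e2^\ell\}$, and the
\emph{window} of $e$ is $[r_e,d_e)$. We have $d_e\le2T$ and
$d_e-r_e\le(1+\e)F_e$.

A \emph{group} consists of the plans with a given class $k$, level $\ell$ and
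deadline $d$. Their windows lie in the group's \emph{span} $[d-3\cdot2^\ell,d)$.
For each class and level, a slot lies in at most $3/\e$ spans. Hence
\begin{equation}\label{eq:spans}
\text{each slot lies in the spans of at most $3L/\e$ groups of each class.}
\end{equation}
The \emph{load} of group $g$ in slot $t$ is
$c_g(t)=\sum_{e\in g:\,t\in A_e}x_e$. Let $c_k(t)$ be the total load of the
class-$k$ groups. Let $N_k(t)$ be the mass of the class-$k$ plans whose windows
contain slot $t$, and let $N(t)=\sum_kN_k(t)$. Then
\begin{equation}\label{eq:N}
\sum_kc_k(t)\le\min\{m,N(t)\},\qquad
\sum_tN(t)=\sum_ex_e(d_e-r_e)\le(1+\e)\Opt.
\end{equation}

\subsection{Stage I: Smoothing the Plans}

We may split a plan into identical copies that share its mass. This changes none
of the quantities above.

\begin{lemma}[Smoothing]\label{lem:smooth}
In polynomial time we can split some plans, mark each plan as \emph{kept} or
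\emph{dropped}, and give each kept plan $e$ rates $\rho_e(t)\ge0$, so that the
following hold for every group $g$.
\begin{enumerate}
\item[(i)] For kept $e\in g$, the rates vanish outside the window of $e$, sum to
$p_e$, and satisfy $\rho_e(t)\le\min\{1,c_g(t)/\theta\}$.
\item[(ii)] The dropped plans of $g$ have mass at most $2\theta L$.
\item[(iii)] The kept load
$\tilde c_g(t)=\sum_{\text{kept }e\in g}x_e\rho_e(t)$ satisfies
$0\le c_g(t)-\tilde c_g(t)\le2\theta L$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $g$, and call slot $t$ \emph{thin} if $c_g(t)<\theta$. In a slot $t$ that is
not thin, a kept plan $e$ has rate $1$ if $t\in A_e$ and rate $0$ otherwise. Let
$u_e$ be the number of thin slots in $A_e$. Plans with $u_e=0$ are kept, with
rate $0$ in the thin slots.

For each $b\in\{0,\dots,L-1\}$, sort the plans of $g$ with
$2^b\le u_e<2^{b+1}$ by release date. Cut the list into consecutive batches
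$B_1,\dots,B_q$, splitting plans where necessary, so that
$\sum_{e\in B_i}x_eu_e$ equals $\theta2^{b+1}$ for $i\ge2$ and is at most this
for $i=1$. Every batch has mass at most $2\theta$. All but the first have mass
at least $\theta\ge1$, so $q\le n+1$. Drop $B_q$ and keep the other batches.
This gives (ii).

Each kept batch now takes over the thin slots of the next batch. For a thin slot
$t$ let $w_i(t)=\sum_{e\in B_i:\,t\in A_e}x_e$, and for $e\in B_i$ with $i<q$
set
\[ \rho_e(t)=\frac{u_e}{\theta2^{b+1}}\,w_{i+1}(t). \]
These rates sum to $u_e$ over the thin slots, and each is at most
$c_g(t)/\theta<1$. The plans of $B_{i+1}$ are released no earlier than $e$ and
have the same deadline, so the rates vanish outside the window of $e$. This
proves (i).

In a thin slot we have $\sum_{e\in B_i}x_e\rho_e(t)\le w_{i+1}(t)$. Summing over
$i$ and $b$ gives $0\le\tilde c_g(t)\le c_g(t)<\theta$. In any other slot,
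$c_g(t)-\tilde c_g(t)$ is the load of the dropped plans. Both cases give (iii).
\end{proof}

Let $\tilde c_k(t)$ be the total kept load of the class-$k$ groups.

\subsection{Stage II: Selecting Jobs and Plans}

We first round $y$, one class at a time. Order the jobs of the class by release
date. While at least three of them have fractional values, take the first three.
Choose a nonzero vector $v$ supported on these three jobs with
$\sum_jp_jv_j=\sum_j\pi_jv_j=0$. The line through the current vector in
direction $v$ meets the unit cube in a segment. Move to one of its two
endpoints, with probabilities that make the expected change zero. Each move
makes at least one more coordinate integral.

Let $y'$ be the final vector, so that $\E[y']=y$, and select
$S=\{j:y'_j>0\}$. Given $y'$, each $j\in S$ makes an independent choice. For
each kept plan $e$ of $j$, it chooses $e$ with probability
$(1-\delta)y'_jx_e/y_j$. It is then a \emph{main} job, and receives $\rho_e(t)$
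processing in each slot $t$. With the remaining probability it is a
\emph{filler}. Define the \emph{nominal cost}
\[ Y=\sum_{\text{chosen }e}(d_e-r_e)+\sum_{\text{fillers }j}p_j. \]

\begin{lemma}\label{lem:select}
The selection has the following properties.
\begin{enumerate}
\item[(i)] The profit of $S$ is always at least $\Pi$.
\item[(ii)] If $J$ is the set of class-$k$ jobs released before some time $t$,
then always $\big|\sum_{j\in J\cap S}p_j-\sum_{j\in J}p_jy_j\big|\le2^{k+2}$.
\item[(iii)] For the correct guess, $\E[Y]\le(1+9\e)\Opt$.
\end{enumerate}
\end{lemma}

\begin{proof}
Every move preserves $\sum_j\pi_jy_j$, which gives (i).

As long as $J$ has three fractional coordinates, the moves in its class stay
inside $J$ and preserve its fractional volume. After that at most two
coordinates in $J$ ever change, including in the final rounding up. Each changes
by less than $1$ in total, which gives (ii).

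Every plan has $p_e\le d_e-r_e$. So, given $y'$, the expected contribution of
$j\in S$ to $Y$ is at most
\[ y'_j\sum_{e\text{ a plan for }j}\frac{x_e}{y_j}(d_e-r_e)+(1-y'_j)p_j. \]
The first terms have total expectation at most $(1+\e)\Opt$, by~\eqref{eq:N}.
The second term is nonzero for at most two jobs of each class, and these jobs
are unforced. So the second terms add up to at most
$\sum_{k:\,2^k\le\e\Opt}2\cdot2^{k+1}\le8\e\Opt$.
\end{proof}

\begin{lemma}[Concentration]\label{lem:conc}
Give each kept plan a coefficient $a_e\in[0,1]$. Let
$M=\sum_{\text{kept }e}a_ex_e$ and $Z=\sum_{\text{chosen }e}a_e$. With
probability at least $1-2T^{-10}$,
\begin{equation}\label{eq:test}
(1-2\delta)M-\theta\ \le\ Z\ \le\ \max\{M,\theta\}.
\end{equation}
\end{lemma}

\begin{proof}
Let $b_j=(1-\delta)\sum_ea_ex_e/y_j$, summing over the kept plans of $j$. Then
$b_j\in[0,1]$ and $\sum_jb_jy_j=(1-\delta)M$. Let $|\lambda|\le1/22$ and
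$\beta=\lambda+\lambda^2$. For $a\in[0,1]$ we have
$\exp(\lambda a)\le1+\beta a$, so
$\E[\exp(\lambda Z)\mid y']\le\exp(\beta\sum_jb_jy'_j)$. On the unit cube define
\[ \Phi(z)=\exp\Big(\sum_j\big(\beta b_jz_j+8\beta^2b_j^2z_j(1-z_j)\big)\Big). \]
Let $v$ have at most three nonzero coordinates. The second derivative of $\Phi$
in direction $v$, divided by $\Phi$, is
\[ \Big(\sum_j\beta b_jv_j\big(1+8\beta b_j(1-2z_j)\big)\Big)^2
   -16\beta^2\sum_jb_j^2v_j^2
   \ \le\ (3\cdot4-16)\,\beta^2\sum_jb_j^2v_j^2\ \le\ 0, \]
by Cauchy--Schwarz and $|\beta|\le1/8$. Thus $\Phi$ is concave along every move,
and Jensen's inequality gives
\[ \E[\exp(\lambda Z)]\le\E[\Phi(y')]\le\Phi(y)
   \le\exp\big((\lambda+11\lambda^2)(1-\delta)M\big). \]
The last step uses $\beta+8\beta^2\le\lambda+11\lambda^2$.

Now apply Markov's inequality. With $\lambda=\delta/22$ and
$(1+\delta/2)(1-\delta)\le1-\delta/2$, the upper bound in~\eqref{eq:test} fails
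with probability at most $\exp(-\delta^2\theta/44)$. With $\lambda=-\delta/22$
and $(1-\delta/2)(1-\delta)\ge1-2\delta$, the lower bound fails with probability
at most $\exp(-\delta\theta/22)$. Both are at most $\exp(-10L)\le T^{-10}$.
\end{proof}

For a kept plan $e$, let $\rem_e(t)=\sum_{\tau\ge t}\rho_e(\tau)$ if $r_e<t$,
and $\rem_e(t)=0$ otherwise. This is nonzero only when slot $t-1$ lies in the
window of $e$. Call the outcome of Stage~II \emph{good} if~\eqref{eq:test} holds
for each of the following choices of coefficients, where all coefficients not
mentioned are zero:
\begin{enumerate}
\item[(a)] $a_e=\theta\rho_e(t)/c_g(t)$ on group $g$, for each $g$ and $t$ with
$c_g(t)>0$;
\item[(b)] $a_e=\rho_e(t)$ on class $k$, for each $k$ and $t$;
\item[(c)] $a_e=\rem_e(t)/2^{k+1}$ on class $k$, for each $k$ and $t$.
\end{enumerate}
These coefficients lie in $[0,1]$ by Lemma~\ref{lem:smooth}(i).
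By~\eqref{eq:spans}, at most $2T(3L^2/\e+2L)\le10T^4$ of the choices are
nonzero. So we can check goodness in polynomial time, and
\begin{equation}\label{eq:good}
\Pr[\text{the outcome is not good}]\le20T^{-6}\le\e/4.
\end{equation}

\subsection{Stage III: Scheduling the Fillers}

Fix a good outcome. The \emph{spare capacity} $\mu_k(t)$ is $c_k(t)$ minus the
processing given to class-$k$ main jobs in slot $t$. Let
\[ R_k(t)=(\text{volume of class-$k$ fillers released before $t$})
          -\sum_{\tau<t}\mu_k(\tau). \]
We first show that the spare capacity closely tracks the arrival of fillers. Put
$\bar\mu=2\delta m+H$.

\begin{lemma}\label{lem:spare}
For all $k$ and $t$ we have $0\le\mu_k(t)\le\bar\mu$ and
\[ -H\ \le\ R_k(t)/2^{k+1}\ \le\ 2\delta N_k(t-1)+H. \]
\end{lemma}

\begin{proof}
In test (a) we have $M\le\theta$ by Lemma~\ref{lem:smooth}(iii), so
$Z\le\theta$. This says that the chosen plans of $g$ use at most $c_g(t)$ in
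slot $t$. Hence $\mu_k(t)\ge0$. Test (b), Lemma~\ref{lem:smooth}(iii)
and~\eqref{eq:spans} give
\[ \mu_k(t)\le c_k(t)-\tilde c_k(t)+2\delta\tilde c_k(t)+\theta
   \le6\theta L^2/\e+2\delta m+\theta\le\bar\mu. \]

For the second claim, restrict all sums to class $k$. Then $R_k(t)=D_1+D_2+D_3$,
where
\begin{align*}
D_1&=\sum_{j\in S:\,r_j<t}p_j-\sum_{j:\,r_j<t}p_jy_j,\\
D_2&=\sum_g\Big(\sum_{\text{dropped }e\in g:\,r_e<t}x_ep_e
      -\sum_{\tau<t}\big(c_g(\tau)-\tilde c_g(\tau)\big)\Big),\\
D_3&=\sum_{\text{kept }e}x_e\rem_e(t)-\sum_{\text{chosen }e}\rem_e(t).
\end{align*}
To verify this identity, write $\rem_e(t)=p_e-\sum_{\tau<t}\rho_e(\tau)$ for
$r_e<t$. The fractional volumes and the kept loads then cancel.

Lemma~\ref{lem:select}(ii) gives $|D_1|\le2\cdot2^{k+1}$. In $D_2$, each of the
two sums for a group $g$ increases with $t$ from $0$ to
$\sum_{\text{dropped }e\in g}x_ep_e\le2\theta L\cdot2^{k+1}$. The two are equal
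unless slot $t-1$ lies in the span of $g$. So
$|D_2|\le(6\theta L^2/\e)2^{k+1}$ by~\eqref{eq:spans}. Finally,
$D_3=2^{k+1}(M-Z)$ for test (c), in which $M\le N_k(t-1)$. Therefore
$-\theta\le D_3/2^{k+1}\le2\delta N_k(t-1)+\theta$. The claim follows because
$2+6\theta L^2/\e+\theta\le H$.
\end{proof}

\para{A tentative schedule.}
In slot $t$, go through the released class-$k$ fillers in order of release date,
with a fixed rule for ties. Give each the minimum of $1$, its remaining
processing time, and what is left of $\mu_k(t)$. This schedule need not finish
every filler. A filler is \emph{pending} at time $t$ if it was released before
$t$ and the tentative schedule has not finished it by time $t$.

\begin{lemma}\label{lem:pending}
At most $4\e N(t-1)+7\e m$ fillers are pending at time $t$.
\end{lemma}

\begin{proof}
Fix a class $k$, and let $V(t)$ be the remaining volume of its pending fillers.
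Let $s\le t$ be the last time such that slot $s-1$ left some of $\mu_k(s-1)$
unused, or $s=0$ if there is none. Every filler pending at time $s$ received a
full unit in slot $s-1$, so $V(s)\le\bar\mu2^{k+1}$. All spare capacity is used
during $[s,t)$. Lemma~\ref{lem:spare} therefore gives
\[ V(t)=V(s)+R_k(t)-R_k(s)\le\big(\bar\mu+2\delta N_k(t-1)+2H\big)2^{k+1}. \]
At most $V(t)/2^k$ pending fillers of the class have not started. At most
$\bar\mu+1$ have started. To see this, take the last of the started ones in the
order, and a slot in which it was processed. Each of the others received a full
unit in that slot.

So the class has at most
$3\bar\mu+1+4\delta N_k(t-1)+4H\le4\delta N_k(t-1)+6\delta m+8H$ pending
fillers. Sum over the $L$ classes, and use $\delta L=\e$ and~\eqref{eq:m}.
\end{proof}

\para{The final schedule.}
Call slot $t$ \emph{quiet} if $N(t)\le m/2$, and \emph{busy} otherwise. Every
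job is offered the same processing as before, with one change: in a quiet slot
$t$, each filler that is pending at time $t+1$ is offered a full unit. A job
accepts its offers until it is complete.

\begin{lemma}\label{lem:final}
The final schedule is feasible. For the correct guess, its total flow time is at
most $Y+18\e(1+\e)\Opt$.
\end{lemma}

\begin{proof}
No job is offered more than one unit in a slot. The offers in a busy slot total
at most $m$, by~\eqref{eq:N}. In a quiet slot they total at most
$m/2+9\e m\le m$, by~\eqref{eq:N} and Lemma~\ref{lem:pending}. So the
wrap-around rule applies. All slots from $2T$ onwards are quiet, so every filler
completes by time $3T$.

A main job completes by the deadline of its plan. Now consider a filler $j$ and
a slot $t\ge r_j$ before the slot in which $j$ completes. The final schedule is
never behind the tentative one, so $j$ is pending at time $t+1$. If $t$ is
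quiet, then $j$ receives a full unit without completing, and this happens at
most $p_j-1$ times. Hence $F_j-p_j$ is at most the number of busy slots $t$ such
that $j$ is pending at time $t+1$. By Lemma~\ref{lem:pending} and~\eqref{eq:N},
\[ \sum_{\text{fillers }j}(F_j-p_j)\le\sum_{\text{busy }t}\big(4\e N(t)+7\e m\big)
   \le18\e\sum_tN(t)\le18\e(1+\e)\Opt. \qedhere \]
\end{proof}

For the correct guess, Lemma~\ref{lem:select}(iii) and Markov's inequality show
that $Y\le(1+\e)(1+9\e)\Opt$ with probability at least $\e/2$.
By~\eqref{eq:good}, with probability at least $\e/4$ this bound holds and the
outcome is good. We run Stage~II $4/\e$ times for each of the $n^{O(1/\e)}$
guesses whose LP is feasible, and return the best schedule obtained from a good
outcome. If no outcome is good, we return any schedule of all the jobs. This
proves the following.

\begin{theorem}\label{thm:many}
Under assumption~\eqref{eq:m}, a randomized algorithm running in time
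$T^{O(1/\e)}$ always returns a feasible solution. With probability at least
$1/2$, its total flow time is at most $(1+O(\e))\Opt$.
\end{theorem}

To prove Theorem~\ref{thm:all}, apply Lemma~\ref{lem:prelim}(iii), so that
$L=O(\log(n/\e))$. Use Theorem~\ref{thm:many} if~\eqref{eq:m} holds and
Theorem~\ref{thm:dp} otherwise, and rescale $\e$ by a constant.

\section{A Logarithmic Approximation without Migration}\label{sec:log}

Finally, we prove Theorem~\ref{thm:log}. We select the jobs as if we had one
machine of speed $m$, and then schedule them on the real machines. The loss in
the second step depends on the selected volume, which is why we included the
term $\gamma p_j$ in the cost.

\begin{lemma}\label{lem:fast}
Suppose a set $S$ of volume $W$ has a schedule of total flow time $F$ on one
machine of speed $m$. Then in polynomial time we can find a non-migratory
schedule of $S$ on $m$ unit-speed machines with total flow time at most
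$2F+O(1+\log\min\{P,n/m\})\,W$.
\end{lemma}

\begin{proof}
Jobs with $p_j>W/m$ have class $\infty$, and there are at most $m$ of them. Any
other job has class $\lfloor\log_2p_j\rfloor$. Below, $k$ ranges over the
integers from the smallest finite class to the largest, $k_{\max}$. Let $W_k$ be
the volume of the jobs of class at most $k$.

Released jobs enter a common \emph{pool}. Each machine has a \emph{stack} and
runs its top job. Whenever possible, we move a job from the pool onto a stack
that is empty or whose top job has strictly larger class. A job leaves its stack
only when it completes.

A stack holds at most one job of each class. While it holds a class-$k$ job, its
machine runs a job of class at most $k$. So the total time that jobs spend on
stacks is at most $W+\sum_kW_k$.

While the pool is nonempty all machines work, so this lasts for time at most
$W/m$. Jobs of class $\infty$ therefore spend total time at most $W$ in the
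pool. Let $V_k(t)$ be the volume of pool jobs of class at most $k$ at time $t$.
While $V_k(t)>0$ all machines run jobs of class at most $k$, so this lasts for
time at most $W_k/m$.

Let $V_k^*(t)$ be the remaining volume of released jobs of class at most $k$ on
the fast machine. Consider a maximal interval on which $V_k>0$. Just before it
begins, our released unfinished jobs of class at most $k$ are all on stacks, so
their remaining volume is less than $m2^{k+2}$. During the interval we process
such jobs at total rate $m$, which the fast machine cannot exceed. Hence
$V_k(t)\le V_k^*(t)+m2^{k+2}$.

Put $w_k=2^{-k-1}$ for $k<k_{\max}$ and $w_{k_{\max}}=2^{-k_{\max}}$, so that
$\sum_{k\ge i}w_k=2^{-i}$. The number of pool jobs of finite class at time $t$
is at most
\[ \sum_kw_kV_k(t)\le\sum_kw_kV_k^*(t)+4m\,\big|\{k:V_k(t)>0\}\big|. \]
The sum on the right is at most twice the number of released unfinished jobs on
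the fast machine. Integrating over $t$, jobs of finite class spend total time at
most $2F+4\sum_kW_k$ in the pool. So the total flow time is at most
$2F+2W+5\sum_kW_k$.

It remains to bound $\sum_kW_k$. Each term is at most $W$, and there are at most
$\log_2P+2$ terms. Also $W_k\le n2^{k+1}$, so the terms with $2^k\le W/n$ add up
to at most $4W$. The other terms have $W/n<2^k\le W/m$, and there are at most
$\log_2(n/m)+1$ of them.
\end{proof}

The fast machine can reproduce an optimal integral $m$-machine schedule slot by
slot. So some feasible set has $F+W\le2\Opt$. After stretching time by a factor
$m$, minimizing $m(F+W)$ is the single-machine problem with release dates
$mr_j$, processing times $p_j$ and $\gamma=m$. The FPTAS of
Section~\ref{sec:few}, with $\e=1/2$, finds in polynomial time a feasible set
with $F+W\le3\Opt$. Applying Lemma~\ref{lem:fast} to this set proves
Theorem~\ref{thm:log}.

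{\small
\begin{thebibliography}{99}

\bibitem{ARW23} A.~Armbruster, L.~Rohwedder, and A.~Wiese.
A PTAS for minimizing weighted flow time on a single machine.
In \emph{STOC}, 2023. arXiv:2208.03127.

\bibitem{AALR02} B.~Awerbuch, Y.~Azar, S.~Leonardi, and O.~Regev.
Minimizing the flow time without migration.
\emph{SIAM J. Comput.}, 31, 2002.

\bibitem{Bansal05} N.~Bansal.
Minimizing flow time on a constant number of machines with preemption.
\emph{Oper. Res. Lett.}, 33, 2005.

\bibitem{Bansal19} N.~Bansal.
On a generalization of iterated and randomized rounding.
In \emph{STOC}, 2019.

\bibitem{Baptiste06} P.~Baptiste.
Scheduling unit tasks to minimize the number of idle periods: a polynomial time
algorithm for offline dynamic power management.
In \emph{SODA}, 2006.

\bibitem{BBCDKS07} P.~Baptiste, P.~Brucker, M.~Chrobak, C.~D\"urr,
S.~A. Kravchenko, and F.~Sourd.
The complexity of mean flow time scheduling problems with release times.
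\emph{J. Scheduling}, 10, 2007. arXiv:cs/0605078.

\bibitem{BCDP15} O.~Bellenguez-Morineau, M.~Chrobak, C.~D\"urr, and D.~Prot.
A note on NP-hardness of preemptive mean flow-time scheduling for parallel
machines. \emph{J. Scheduling}, 18, 2015. arXiv:1404.5424.

\bibitem{CK06} M.~Charikar and S.~Khuller.
A robust maximum completion time measure for scheduling.
In \emph{SODA}, 2006.

\bibitem{CKZ01} C.~Chekuri, S.~Khanna, and A.~Zhu.
Algorithms for minimizing weighted flow time.
In \emph{STOC}, 2001.

\bibitem{DLY90} J.~Du, J.~Y.-T. Leung, and G.~H. Young.
Minimizing mean flow time with release time constraint.
\emph{Theoret. Comput. Sci.}, 75:347--355, 1990.

\bibitem{FL81} W.~Fernandez de la Vega and G.~S. Lueker.
Bin packing can be solved within $1+\e$ in linear time.
\emph{Combinatorica}, 1, 1981.

\bibitem{GK07} N.~Garg and A.~Kumar.
Minimizing average flow-time: upper and lower bounds.
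In \emph{FOCS}, 2007.

\bibitem{GKM08} N.~Garg, A.~Kumar, and V.~N. Muralidhara.
Minimizing total flow-time: the unrelated case.
In \emph{ISAAC}, 2008.

\bibitem{GKKS09} A.~Gupta, R.~Krishnaswamy, A.~Kumar, and D.~Segev.
Scheduling with outliers. arXiv:0906.2020, 2009.

\bibitem{HO14} N.~J.~A. Harvey and N.~Olver.
Pipage rounding, pessimistic estimators and matrix concentration.
In \emph{SODA}, 2014.

\bibitem{LR07} S.~Leonardi and D.~Raz.
Approximating total flow time on parallel machines.
\emph{J. Comput. Syst. Sci.}, 73(6):875--891, 2007.

\bibitem{McN59} R.~McNaughton.
Scheduling with deadlines and loss functions.
\emph{Management Sci.}, 6, 1959.

\bibitem{OpenAI26} OpenAI.
A polynomial-time algorithm for three-machine unit-job scheduling.
Preprint, \texttt{github.com/openai/math}, September 2026.

\bibitem{SS10} B.~Saha and A.~Srinivasan.
A new approximation technique for resource-allocation problems.
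arXiv:1001.1470, 2010.

\bibitem{SW99} P.~Schuurman and G.~J. Woeginger.
Polynomial time approximation algorithms for machine scheduling: ten open
problems. \emph{J. Scheduling}, 2, 1999.

\end{thebibliography}
}

\appendix

\section{Proof of Lemma~\ref{lem:prelim}: Integrality and Scaling}
\label{app:prelim}

\noindent\textbf{Part (i).}
We use the flow argument given for equal processing times
in~\cite{BBCDKS07}, where it is credited to Baptiste. Take any schedule of a set
$S$, with completion times $C_j$. Build a network in which job $j\in S$ supplies
$p_j$ units and each slot absorbs at most $m$. Job $j$ has an arc of capacity
$1$ to each slot $t$ with $r_j\le t\le\lfloor C_j\rfloor$. The arc to slot
$\lfloor C_j\rfloor$ costs $1$, and the others cost $0$.

The schedule gives a feasible flow of cost at most
$\sum_j(C_j-\lfloor C_j\rfloor)$. An integral flow of no greater cost defines an
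integral schedule. In it, $j$ completes by time $\lfloor C_j\rfloor$ plus the
flow on its arc of cost $1$. So the sum of completion times does not increase.

\para{Part (ii).}
Let $Q=\sum_jp_j$. Call a schedule \emph{active} if some machine works whenever
a selected job is released and unfinished. Any schedule can be made active in
polynomial time without delaying a job: follow it, omitting jobs that are
already complete, and run a released unfinished job whenever all machines would
otherwise idle. In an active schedule every flow time is at most $Q$. So if two
consecutive release dates differ by more than $Q$, shrinking the gap to $Q$
preserves the active schedules and their costs. Do this for every gap, and shift
the first release date to $1$.

\para{Part (iii).}
Guess the largest processing time $p^*$ in an optimal set, so that
$p^*\le\Opt$. Delete all longer jobs, and skip the guess if the profit target
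can no longer be met. Round all release dates and processing times up to
multiples of $\Delta=\e p^*/(4n^2)$, and use $\Delta$ as the unit of time. The
processing times are now $O(n^2/\e)$, so part (ii) gives horizon $O(n^4/\e)$.

For the correct guess, take an optimal schedule of the original instance and
delay it by $\Delta$. When a job completes its original work, pause all other
jobs for time $\Delta$ while it receives its additional work. The result is
feasible for the rounded instance, and each job completes at most $(n+1)\Delta$
later than before. The terms $\gamma p_j$ grow by at most $n^2\Delta$ in total.
In the original units, the rounded optimum is thus at most
$\Opt+(2n^2+n)\Delta$.

Conversely, a schedule of the rounded instance gives one for the original in
which each flow time is at most $\Delta$ larger. An $\alpha$-approximation
therefore converts to a solution of cost at most
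\[ \alpha\big(\Opt+(2n^2+n)\Delta\big)+n\Delta\le\alpha(\Opt+4n^2\Delta)
   \le\alpha(1+\e)\Opt. \]

\end{document}
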